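\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\df}{def}
\newcommand*{\A}{\mathbb{A}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\cM}{\mathcal{M}}
\newcommand*{\cE}{\mathcal{E}}
\newcommand*{\cK}{\mathcal{K}}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\norm}[1]{\lVert #1\rVert}

\title{Tur\'an numbers of complete bipartite graphs:\\ exponential obstructions and quadratic constructions}
\author{Claude}
\date{Autonomous unpublished manuscript}

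\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth hypersurface in $\R^s\times\R^s$ always contains a product $S\times T$ with $\abs{S}=s$ and $\abs{T}$ exponential in $s$. The previous bound on $\abs{T}$ was linear. Over $\C$ we obtain $\abs{T}=2^{s-2}$, and show that the base $2$ is optimal. We also construct $K_{s,t}$-free graphs with $\Omega(n^{2-1/s})$ edges for large $s$ and $t>4.76^s$, improving on Bukh's threshold $9^{s+o(s)}$.
\end{abstract}

\section{Introduction}

Let $\ex(H,n)$ denote the greatest number of edges in an $n$-vertex graph with no subgraph isomorphic to $H$. Its one-sided analogue $z(n;s,t)$ is the greatest number of edges in a bipartite graph with two parts of size $n$ in which no $s$ vertices of the first part have $t$ common neighbors. By the theorem of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}, both $\ex(K_{s,t},n)$ and $z(n;s,t)$ are $O(n^{2-1/s})$. For $\ex(K_{s,t},n)$ with $t\geq s$, a matching lower bound is known when
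\begin{align*}
&s=2,3,&&\text{Erd\H{o}s--R\'enyi--S\'os \cite{ERS}, Brown \cite{Brown}},\\
&t>s!,&&\text{Koll\'ar--R\'onyai--Szab\'o \cite{KRS}},\\
&t>(s-1)!,&&\text{Alon--R\'onyai--Szab\'o \cite{ARS}},\\
&t>9^{s+o(s)},&&\text{Bukh \cite{Bukh}}.
\end{align*}
For $z(n;s,t)$ it suffices that $t>3^{s+o(s)}$ \cite{Bukh}.

In all these constructions the edges are the points, over a finite field, of a hypersurface in a product of two $s$-dimensional varieties. A copy of $K_{s,t}$ corresponds to an \emph{$s$-by-$t$ grid} on the hypersurface, that is, a subset $S\times T$ with $\abs{S}=s$ and $\abs{T}=t$, or to a $t$-by-$s$ grid. One would therefore like to know which grids a hypersurface can avoid.

Blagojevi\'c, Bukh and Karasev \cite{BBK} found an obstruction by equivariant topology. They proved that if $p$ is prime and $s=2\lceil (p-1)/4\rceil+2$, then a continuous function on $\R^s\times\R^s$ is constant on a $p$-by-$p$ grid, and that a smooth hypersurface contains such a grid. This excludes real constructions of $K_{s,t}$-free graphs for $t$ up to at most $2s-3$, far below the range in which constructions exist. Our first result shows that exponential growth of $t$ is necessary. By a smooth hypersurface we mean a non-empty $C^\infty$ submanifold of codimension one, not necessarily closed.

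\begin{theorem}\label{thm_real}
There is an absolute constant $c>1$ such that, for all sufficiently large $s$, every smooth hypersurface in $\R^s\times\R^s$ contains an $s$-by-$t$ grid with $t\geq c^s$.
\end{theorem}

\begin{corollary}
For $c$ and $s$ as above, every smooth function $f\colon\R^s\times\R^s\to\R$ is constant on an $s$-by-$t$ grid with $t\geq c^s$.
\end{corollary}
\begin{proof}
If $f$ is not constant, apply the theorem to its level set near a regular point.
\end{proof}

Our proof uses derivatives and large $s$, so for continuous functions, for square grids, and for small $s$ it adds nothing to \cite{BBK}. The constant $c$ that it gives is close to $1$. Over the complex numbers we can determine the correct base.

\begin{theorem}\label{thm_complex}
For $s\geq 2$, every non-empty complex analytic hypersurface in an open subset of $\C^s\times\C^s$ contains an $s$-by-$2^{s-2}$ grid.
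\end{theorem}

Both theorems are local, so they hold in a product of any two $s$-dimensional manifolds. Like the obstruction in \cite{BBK}, they concern characteristic zero, and do not address equations that change with the finite field.

In the opposite direction, \cite{BBK} gives an integer polynomial on $\C^s\times\C^s$ whose zero set has no $s$-by-$t$ and no $t$-by-$s$ grid for $t=s^{4s}$. We make this bound exponential, and match Theorem~\ref{thm_complex} when only one orientation is forbidden. Put
\[
\ell=\bigl\lceil(2s^2)^{1/3}\bigr\rceil,\qquad D=s^2+\ell,\qquad \tau_s=D^{2\ell}=\exp\bigl(O(s^{2/3}\log s)\bigr).
\]

\begin{theorem}\label{thm_poly}
For every $s\geq 2$ there are integer polynomials $f_1,f_2$ on $\C^s\times\C^s$, each having a real zero with non-zero gradient, such that
\begin{enumerate}
\item[(a)] $\{f_1=0\}$ has no $s$-by-$t$ grid for $t>2^s\tau_s$;
\item[(b)] $\{f_2=0\}$ has neither an $s$-by-$t$ nor a $t$-by-$s$ grid for $t>2^{6s}\tau_s$.
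\end{enumerate}
\end{theorem}

Thus the largest $t$ for which an $s$-by-$t$ grid is unavoidable is $2^{s+o(s)}$ over $\C$, and $2^{\Theta(s)}$ over $\R$. For graphs the vertex set need not be an affine space, and we lower Bukh's bases $9$ and $3$ to $2^{9/4}<4.76$ and $2$.

\begin{theorem}\label{thm_turan}
Let $s\geq 2$. Then $\ex(K_{s,t},n)=\Theta(n^{2-1/s})$ for every $t>2^{\lceil 9s/4\rceil+3}\tau_s$, and $z(n;s,t)=\Theta(n^{2-1/s})$ for every $t>2^s\tau_s$.
\end{theorem}

Following \cite{BBK}, we obtain our hypersurfaces by pairing two embeddings. A map into $\C^N$ is \emph{$s$-regular} if it sends any $s$ distinct points to linearly independent vectors. Call $Y\subset\C^b$ a \emph{quadratic variety} if it has pure dimension $s$ and is a non-empty Zariski-open subset of the zero set of $b-s$ polynomials of degree at most $2$. Given polynomials $h_1,\dotsc,h_\ell$ of degree at most $D$ on $\C^b$, let $\psi_h(y)$ be the vector listing the monomials in $y$ of degree at most $2$, and the powers $h_j(y)^k$ for $1\leq j\leq\ell$ and $1\leq k\leq D$.

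\begin{proposition}\label{prop_nondeg}
Let $X$ be an $s$-dimensional quasi-affine variety and $Y\subset\C^b$ a quadratic variety, both defined over a finitely generated field $K\subset\C$. Suppose that the coefficients of $h_1,\dotsc,h_\ell$ and the entries of a matrix $C$ are algebraically independent over $K$. Let $\varphi$ be an $s$-regular polynomial map on $X$ defined over $K(h)$. Then the zero set of
\[
f(x,y)=\varphi(x)^{T}C\,\psi_h(y)
\]
in $X\times Y$ has no $s$-by-$t$ grid for $t>2^b\tau_s$.
\end{proposition}

Call $Y\subset\C^b$ \emph{$s$-regular} if the monomials of degree at most $2$ define an $s$-regular map on it. These are the $s$-wise $2$-independent sets of \cite{Bukh}.

\begin{lemma}\label{lem_reg}
Let $s\geq 2$.
\begin{enumerate}
\item[(a)] There is an $s$-regular quadratic variety in $\C^b$ for $b=\lceil 9s/4\rceil+3$.
\item[(b)] There is an $s$-regular quadratic variety in $\C^{6s}$ which is the graph of a polynomial map $\C^s\to\C^{5s}$ with rational coefficients.
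\end{enumerate}
\end{lemma}

The ideas of cutting out an independent vertex set by generic equations, and of allowing a few equations of high degree, are from \cite{Bukh}. Our gain has two sources. Proposition~\ref{prop_nondeg} lets us work in degree $2$. In Lemma~\ref{lem_reg}(a) we do not eliminate all dependent tuples by equations, but only confine them to a proper subvariety, which we then delete.

\begin{proof}[Proof of Theorem~\ref{thm_poly}]
For (a), apply Proposition~\ref{prop_nondeg} with $X=Y=\C^s$, $b=s$, and $\varphi$ the list of monomials of degree at most $s$. For (b), let $X=Y\cong\C^s$ be given by Lemma~\ref{lem_reg}(b), let $\varphi=\psi_h$, and apply the proposition to both $C$ and $C^T$.

In either case, the parameters $(h,C)$ for which the forbidden grids are absent form a constructible set defined over $\Q$. It contains a generic point, and hence a non-empty Zariski-open set. Choose a rational point of this set close to parameters that give $f=x_1$. Then $f$ has a real zero with non-zero gradient, and we clear denominators.
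\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_turan}]
For $\ex(K_{s,t},n)$ take $X=Y$ from Lemma~\ref{lem_reg}(a) and $\varphi=\psi_h$. For $z(n;s,t)$ take the data used for Theorem~\ref{thm_poly}(a). By Proposition~\ref{prop_nondeg}, the set $V=\{f=0\}\subset X\times Y$ has none of the forbidden grids. The function $f$ is non-constant on every component of $X\times Y$, and its constant term is generic, so $\dim V=2s-1$.

The existence of varieties with these dimensions and without these grids, described by a given number of polynomials of given degrees, is a first-order statement. By the Lefschetz principle \cite[Corollary~2.2.10]{Marker} it holds over $\overline{\F}_p$ for some prime $p$. Let $\F_{q_0}$ be a field of definition of the resulting $X$, $Y$, $V$ and of their components. As $q$ runs over the powers of $q_0$, the varieties $X$ and $Y$ have $O(q^s)$ points over $\F_q$, while $V$ has $\Omega(q^{2s-1})$ points by the Lang--Weil estimate \cite{LW}. Take the bipartite graph with edge set $V(\F_q)$ for the largest $q$ for which it has at most $n$ vertices, and add isolated vertices. It has $\Omega(n^{2-1/s})$ edges.
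\end{proof}

\section{Large grids on hypersurfaces}

We regard a hypersurface $\{f=0\}$ as a family of hypersurfaces $\{f(x,\cdot)=0\}$ in the $y$-space. The plan is to make $s$ members of the family meet very non-transversally, and then to split the point of intersection into many points. We first show that their tangent planes can be prescribed. Let $\F$ be $\R$ or $\C$, and let $\A=\{\xi\in\F^s:\xi_s=1\}$. Over $\C$, smooth means holomorphic.

\begin{lemma}\label{lem_chart}
Let $s\geq2$, and let $V\subset\F^s\times\F^s$ be a smooth hypersurface that contains no product of two infinite sets. After a permutation of the $y$-coordinates, some open piece $V_0$ of $V$ has an equation $f(x,y)=y_s-h(x,y_1,\dotsc,y_{s-1})=0$ such that $\nabla_xf\neq0$ and
\[
\gamma\colon(x,y)\mapsto\bigl(y,\nabla_yf(x,y)\bigr)
\]
is a diffeomorphism of $V_0$ onto a product of open balls $U\times\Omega\subset\F^s\times\A$.
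\end{lemma}
\begin{proof}
Let $f$ be a local equation of $V$ with non-zero differential. If $\nabla_xf$ or $\nabla_yf$ vanishes on an open piece of $V$, then that piece is locally a product. So we may assume that neither vanishes anywhere, and that $f$ has the stated form. It suffices to show that $d\gamma$ is injective at some point.

Let $\alpha$ be the restriction of $\sum_jf_{y_j}dy_j$ to $V$. Then $\ker\alpha=\ker d_xf\oplus\ker d_yf$, and $d\alpha=\sum f_{x_iy_j}dx_i\wedge dy_j$. Hence the kernel of $d\alpha$ on $\ker\alpha$ is $L\oplus R$, where $L$ and $R$ are the left and right kernels of the pairing $(f_{x_iy_j})$ between these two $(s-1)$-dimensional spaces. Note that $\dim L=\dim R$ and $\ker d\gamma\subset L$.

If $d\gamma$ is nowhere injective, then $\dim L$ equals a constant $r\geq1$ on some open set. There $L\oplus R$ is integrable, being the Cauchy characteristic distribution of $\ker\alpha$. A leaf has dimension $2r$, and its projections to the two factors have constant rank $r$. So the leaf is locally a product of two $r$-dimensional manifolds, a contradiction.
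\end{proof}

We may assume from now on that we are in the situation of the lemma. Write $\gamma^{-1}(y,\xi)=(x(y,\xi),y)$. Since $\nabla_xf\neq0$, for fixed $y$
\begin{equation}\label{eq_jet}
x\mapsto\bigl(f(x,y),\nabla_yf(x,y)\bigr)\in\F\times\A\quad\text{is a local diffeomorphism at }x(y,\xi).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm_complex}]
Work in the smooth locus. Fix $y_0\in U$, take distinct collinear points $\xi_1,\dotsc,\xi_s\in\Omega$, and put $x_i=x(y_0,\xi_i)$. If $y_0$ is not an isolated common zero of the functions $f(x_i,\cdot)$, we are done. Otherwise, subtracting linear combinations of the first two functions makes the other $s-2$ vanish to second order at $y_0$. The multiplicity of an isolated zero is at least the product of the orders of vanishing, and is conserved under small perturbations (see \cite[Chapter~2]{Chirka}). So for all nearby $(x'_1,\dotsc,x'_s)$ there are at least $2^{s-2}$ common zeros near $y_0$, counted with multiplicity. As $\nabla_xf\neq0$, the equations $f(x'_i,y)=0$ define a manifold in the variables $(x'_1,\dotsc,x'_s,y)$. By Sard's theorem, applied to its projection to $(x_1',\dotsc,x_s')$, we can choose the $x'_i$ so that all these zeros are simple.
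\end{proof}

Over $\R$ a multiple zero need not split into real ones, and we must look at the second-order terms. Call a tuple of quadratic forms \emph{$\rho$-thin} if their restrictions to some subspace of codimension at most $\rho$ span a space of dimension at most $\rho$. A zero of a map is \emph{simple} if the differential there is invertible.

\begin{lemma}\label{lem_zeros}
Let $\rho$ be a sufficiently large integer, and let $k=\lfloor\rho/40000\rfloor$. Let $n\geq m$, and let $q=(q_1,\dotsc,q_m)$ be a tuple of quadratic forms on $\R^n$ that is not $\rho$-thin. Then there are an $m$-dimensional subspace $E\subset\R^n$ and an affine map $a\colon E\to\R^m$ such that $q|_E+a$ has at least $\frac16(1.09)^k$ simple zeros.
\end{lemma}

The first step of the proof is a minimization in the manner of Kempf and Ness \cite{KN}. For complex tensors a similar link between slice rank and balancing is due to Derksen \cite{Derksen}. The second step counts real zeros by integral geometry, as in \cite{EK}.

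\begin{proof}
Put $\eps=4/\rho$. We identify forms with symmetric matrices, and write $\norm{\cdot}$ for the Frobenius norm of a matrix or of a tuple of matrices. Note that $q\neq 0$ and $m>\rho$.

\smallskip\noindent\textbf{1.} For $A\in GL_n(\R)$ and $B\in GL_m(\R)$ of operator norm at most $1$, set
\[
p_i=\sum_jB_{ij}A^Tq_jA,\qquad\Delta=\abs{\det A}^2\abs{\det B},\qquad\Psi(A,B)=\norm{p}\,\Delta^{-\eps}.
\]
We claim that $\Psi$ attains its minimum. If not, there is a sequence along which $\Psi$ is bounded and $\Delta\to0$. Each of $A$ and $B$ has at most $4/\eps=\rho$ singular values below $\Delta^{\eps/4}$. So there are subspaces $N\subset\R^n$ and $\Lambda\subset\R^m$ of codimension $\rho$ whose unit vectors have preimages of length at most $\Delta^{-\eps/4}$ under $A$ and $B^T$ respectively. For unit vectors $v\in N$ and $\lambda\in\Lambda$,
\[
\Bigl|\sum_j\lambda_jq_j(v)\Bigr|\leq\Delta^{-3\eps/4}\norm{p}=O(\Delta^{\eps/4}).
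\]
A limit point of the pairs $(N,\Lambda)$ shows that $q$ is $\rho$-thin. This proves the claim.

Take a minimizer, and rescale $p$ so that $\norm{p}=1$. For a unit vector $u$ and $\sigma\geq0$, replacing $A$ by $Ae^{-\sigma uu^T}$, or $B$ by $e^{-\sigma uu^T}B$, cannot decrease $\Psi$. Differentiating at $\sigma=0$ gives $\sum_i\abs{p_iu}^2\leq\eps$ and $\norm{\sum_iu_ip_i}^2\leq\eps$, respectively. By an orthogonal change of the index $i$ we make all the $p_i$ but one traceless, and we discard that one. For the remaining $m-1$ forms, the positive semidefinite matrices $S=\sum_ip_i^2$ and $\Gamma=(\tr p_ip_j)_{i,j}$ have operator norm at most $\eps$ and trace in $[1-\eps,1]$. In particular $\tr S^2\leq\eps$ and $\tr\Gamma^2\leq\eps$.

\smallskip\noindent\textbf{2.} Let $g_0,\dotsc,g_k$ be independent standard Gaussian vectors in $\R^n$. Consider the map $u\mapsto[p(\sum u_ig_i)]$ from $\R P^k$ to $\R P^{m-2}$, on the open set where it is defined. Let $Z$ be the number of preimages of a uniformly random projective subspace of codimension $k$. By Crofton's formula \cite{Howard}, for fixed $g_i$ the mean of $Z$ is the average of the Jacobian of the map over $\R P^k$. The joint law of the $g_i$ is $O(k+1)$-invariant, so $\E Z$ is the expected Jacobian at $u=(1,0,\dotsc,0)$. Let $\phi=p(g_0)$, and let $X$ be the matrix with rows $(p_ig_0)^T$. Then
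\begin{equation}\label{eq_crofton}
\E Z=\E\prod_{i=1}^k\frac{2\operatorname{dist}\bigl(Xg_i,\spn(\phi,Xg_1,\dotsc,Xg_{i-1})\bigr)}{\abs{\phi}}.
\end{equation}

Put $C=XX^T$, so that $C_{ij}=g_0^Tp_ip_jg_0$. For any matrix $M$, the variable $g_0^TMg_0$ has mean $\tr M$ and variance at most $2\norm{M}^2$. Hence
\[
\E\abs{\phi}^2\leq2,\qquad\E\tr C\geq1-\eps,\qquad\operatorname{Var}\tr C\leq2\eps,\qquad\E\norm{C}^2\leq\tr\Gamma^2+2\tr S^2\leq3\eps.
\]
For small $\eps$, the inequalities of Markov and Chebyshev show that with probability at least $\frac13-\frac1{12}-\frac1{12}=\frac16$ we have
\[
0<\abs{\phi}^2\leq3,\qquad\norm{C}^2\leq36\eps,\qquad\tr C\geq0.99.
\]
Fix such a $g_0$. The vectors $Xg_i$ are independent Gaussians with covariance $C$. The squared distance from $Xg_i$ to a fixed subspace of dimension at most $k$ has mean at least $\tr C-\sqrt{k}\norm{C}\geq0.93$, and variance at most $72\eps$. For small $\eps$ the mean distance is thus at least $0.95$. Integrating over $g_k,\dotsc,g_1$ in turn in \eqref{eq_crofton}, we get $\E Z\geq\frac16(1.9/\sqrt3)^k\geq\frac16(1.09)^k$.

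\smallskip\noindent\textbf{3.} Almost surely the $g_i$ are linearly independent and, by Sard's theorem, all the intersections counted by $Z$ are transversal. Passing to an affine chart, we obtain $k$ independent combinations $\tilde q_1,\dotsc,\tilde q_k$ of the $q_j$ that have at least $\frac16(1.09)^k$ simple common zeros on some affine $k$-plane. Complete them to an invertible linear transform $\tilde q$ of $q$. Let $E$ be an $m$-dimensional subspace containing the plane, and let the affine functions $a_{k+1},\dotsc,a_m$ cut out the plane in $E$. For small $\delta>0$ the simple zeros persist as simple solutions of
\[
\tilde q_i=0\quad(i\leq k),\qquad\delta\tilde q_i+a_i=0\quad(i>k).
\]
This system is equivalent to one of the form $q|_E+a=0$.
\end{proof}

We return to the real hypersurface $V$. Let $s$ be large, and put
\[
\rho=\lfloor s/50\rfloor,\qquad m=6\rho.
\]
Let $\Phi(y,\xi)$ be the Hessian of $f$ in the $y$-variables at $(x(y,\xi),y)$, and define
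\[
q_{\xi,\eta}=\Phi\bigl(y,\tfrac{\xi+\eta}2\bigr)-\tfrac12\Phi(y,\xi)-\tfrac12\Phi(y,\eta).
\]
A \emph{configuration} consists of a point $y\in U$ and linearly independent vectors $\xi_1,\eta_1,\dotsc,\xi_m,\eta_m\in\Omega$. It is \emph{thin} if the forms $q_{\xi_j,\eta_j}$, restricted to the orthogonal complement $K$ of these $2m$ vectors, are $\rho$-thin. Lemma~\ref{lem_zeros} will apply as soon as one configuration is not thin. The main work lies in the remaining case.

\begin{proposition}\label{prop_thin}
If all configurations are thin, then $V$ contains a set $S\times T$ with $\abs{S}=s$ and $T$ infinite.
\end{proposition}

The argument is a non-linear counterpart of the classical link between a degenerate second fundamental form and a deficient variety of tangent lines; see \cite{GH}.

\begin{proof}
Points of $U\times\R^s$ will be written $p=(y,v)$, and $\Pi(p)=\A\cap v^\perp$. Whenever $v\neq0$ and $\Pi(p)$ is non-empty, it is an affine space of dimension $s-2$.

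\smallskip\noindent\textbf{1.} We first find a submanifold $\cM\subset U\times(\R^s\setminus\{0\})$ of codimension at most $\rho$, a smooth family of subspaces $W(p)\subset\R^s$ of dimension at most $3m$ for $p\in\cM$, a point $p_0\in\cM$, and vectors $\xi^0,\eta^0\in\Omega\cap\Pi(p_0)$ independent modulo $W(p_0)$, such that
\begin{equation}\label{eq_free}
q_{\xi,\eta}v\in W(p)+\spn(\xi,\eta)
\end{equation}
for all $p\in\cM$ near $p_0$ and all $\xi,\eta\in\Pi(p)$ near $\xi^0,\eta^0$.

Thinness is a semialgebraic condition on the vectors $\xi_j,\eta_j$ and the matrices $q_{\xi_j,\eta_j}$. So a subspace $N\subset K$ of codimension $\rho$ that witnesses it can be chosen as a semialgebraic function of these data. This function is smooth on each of finitely many submanifolds that partition its domain \cite{BCR}. Their preimages in the space of configurations are locally closed, so one of them has non-empty interior. Thus $N$ varies smoothly over some open set of configurations.

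For $0\leq j\leq m$, let $\cK_j$ be the manifold of tuples $(y,v,\xi_1,\eta_1,\dotsc,\xi_j,\eta_j)$ in which $v$ is not a multiple of $(0,\dotsc,0,1)$ and $\xi_i,\eta_i\in\Omega\cap v^\perp$. The forgetful maps $\cK_{j+1}\to\cK_j$ are submersions. The condition $v\in N$ defines a submanifold $\cE\subset\cK_m$ of codimension $\rho$. Put
\[
W_j=\spn(\xi_i,\ \eta_i,\ q_{\xi_i,\eta_i}v:\ i\leq j).
\]
On $\cE$ we have $\dim W_m\leq2m+2\rho$, because the orthogonal projection of $W_m$ to $N$ has dimension at most $\rho$, and $\dim N^\perp=2m+\rho$.

Shrink $\cE$ so that every $\dim W_j$ is constant, and every projection $\cE\to\cK_j$ is a submersion onto a submanifold $\cE_j$. The codimension of $\cE_j$ in $\cK_j$ is non-decreasing in $j$ and at most $\rho$. So it stays the same in at least $m-\rho$ of the steps from $j$ to $j+1$. Since $3(m-\rho)>2m+2\rho$, in one of these steps $\dim W_{j+1}\leq\dim W_j+2$. For this $j$, the manifold $\cE_{j+1}$ is open in the preimage of $\cE_j$. In other words, the pair $(\xi_{j+1},\eta_{j+1})$ can be varied freely in $\Pi(p)$. In particular it can be made independent modulo $W_j$. Let $\cM$ be a small piece of $\cE_0$, and let $W$ be the value of $W_j$ along a local section of $\cE_j\to\cE_0$. Then \eqref{eq_free} holds.

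\smallskip\noindent\textbf{2.} Put $\mu^0=(\xi^0+\eta^0)/2$. We show that there are a matrix $B(p)$ and a scalar $\lambda(p,\xi)$, both smooth, such that
\begin{equation}\label{eq_lin}
\omega(p,\xi):=\Phi(y,\xi)v-B(p)^T\xi-\lambda(p,\xi)\xi\in W(p)
\end{equation}
for $p$ near $p_0$ and $\xi\in\Pi(p)$ near $\mu^0$.

Fix $p$. Let $\pi$ be the orthogonal projection to $W^\perp$, and let $\psi(\xi)=\pi\Phi(y,\xi)v$. By \eqref{eq_free}, the vector $\psi(\frac{\xi+\eta}2)-\frac12\psi(\xi)-\frac12\psi(\eta)$ is a combination of $\pi\xi$ and $\pi\eta$ with smooth coefficients. Differentiate once in $\xi$ and once in $\eta$, both times in a direction $a$ parallel to $\Pi(p)$. With $\mu=(\xi+\eta)/2$ this gives $\psi''_\mu(a,a)\in\spn(\pi\mu,\pi a,\pi(\xi-\eta))$. The difference $\xi-\eta$ can be varied with $\mu$ fixed, and $\pi$ has rank at least $s-2-3m\geq4$ on such differences. Hence
\begin{equation}\label{eq_second}
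\psi''_\mu(a,a)\in\spn(\pi\mu,\pi a).
\end{equation}
Extend $\psi$ homogeneously of degree one to an open cone in $v^\perp$. Then $\psi''_\mu(\mu,\cdot)=0$, so \eqref{eq_second} holds for all $a\in v^\perp$.

Choose $w^0\in W^\perp$ with $\mu^0\cdot w^0=1$. Subtracting a scalar function times $\pi\xi$ from $\psi(\xi)$ preserves \eqref{eq_second}, so we may assume that $\psi\cdot w^0=0$. Restrict $\psi$ to the slice $\xi\cdot w^0=1$. For $a$ parallel to the slice, \eqref{eq_second} now says that $\psi''_\mu(a,a)$ is proportional to $\pi a$. It is quadratic in $a$, and $\pi$ has rank at least $2$, so by unique factorization $\psi''_\mu(a,a)=\alpha_\mu(a)\pi a$ for a linear form $\alpha_\mu$. The symmetry of the third derivative gives
\[
(\partial_b\alpha)(a)\,\pi a=\tfrac12(\partial_a\alpha)(b)\,\pi a+\tfrac12(\partial_a\alpha)(a)\,\pi b.
\]
For independent $\pi a,\pi b$ we get $(\partial_b\alpha)(a)=\frac12(\partial_a\alpha)(b)$. Exchanging $a$ and $b$ shows that both sides vanish. So $\alpha$ does not depend on $\mu$, and $\psi(\xi)-\frac12\alpha(\xi)\pi\xi$ is affine on the slice, for any linear extension of $\alpha$. An affine map on the slice is the restriction of a linear map, and \eqref{eq_lin} follows by homogeneity. All the choices can be made smoothly in $p$.

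\smallskip\noindent\textbf{3.} Next we derive a differential equation. Let
\[
L(p)=\{w\in W(p)^\perp:\ (w,-Bw)\text{ and }(0,w)\text{ are tangent to }\cM\text{ at }p\}.
\]
Its dimension $d$ is at least $s-3m-2\rho=s-20\rho$. Moving $p_0=(y_0,v_0)$ and $\mu^0\in\Pi(p_0)$ slightly, we may assume that $d$ is constant near $p_0$, and that $\mu^0$ is not orthogonal to $L(p_0)$. From now on $p$ is near $p_0$ and $x$ is near $x(y_0,\mu^0)$. We write $\xi=\nabla_yf(x,y)$, and extend $\lambda$ smoothly to all $\xi\in\A$ near $\mu^0$.

Choose a smooth trivialization $c\mapsto w_c(p)$ of $L$, where $c\in\R^d$. For $\kappa\in\R$ define functions, a $1$-form, and a vector field on $\cM$ by
\[
F_x=f(x,y),\quad G_x=\xi\cdot v,\quad\theta_{x,\kappa}=dG_x-(\lambda+\kappa)\,dF_x,\quad e_{c,\kappa}=(w_c,\ \kappa w_c-Bw_c).
\]
We drop subscripts when they are clear. At every point
\begin{equation}\label{eq_vertical}
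dF(e_c)=\theta(0,w_c)=\xi\cdot w_c.
\end{equation}
On $\cM_x=\{F_x=G_x=0\}$, equation \eqref{eq_lin} gives, for a tangent vector $(u,z)$ of $\cM$,
\begin{equation}\label{eq_theta}
\theta(u,z)=\xi\cdot(z+Bu-\kappa u)+\omega\cdot u.
\end{equation}
In particular $\theta(e_c)=0$ on $\cM_x$. Taking $c$ with $\xi\cdot w_c\neq0$ in \eqref{eq_vertical}, we see that $dF$ and $\theta$ are independent there. So $\cM_x$ is a submanifold, and they span its conormal space.

Let $e=e_c$, where $w=w_c(p)$ is not parallel to $v$. We claim that at a point $p$ where $F_x=G_x=\xi\cdot w=0$, the Lie derivative satisfies
\begin{equation}\label{eq_lie}
\mathcal L_e\theta=a\,\theta+b\,dF,\qquad\text{where $b=b(p,c,\kappa)$ does not depend on $x$.}
\end{equation}
By Cartan's formula, $\mathcal L_e\theta=-e(\lambda)\,dF+dF(e)\,d\lambda+d(\theta(e))$. The second term is zero, and the third is conormal to $\cM_x$. So the identity holds with some $a$ and $b$, which are continuous functions of $\xi$. Here $\xi$ ranges over an open subset of $\A\cap\{v,w\}^\perp$, and determines $x$.

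To see that $b$ is constant, evaluate the identity on another field $e'=e_{c'}$. Since $e$ is tangent to $\cM_x$ at $p$, we have $e(\theta(e'))=0$, and hence
\[
b\;\xi\cdot w_{c'}=-\theta([e,e']).
\]
The vector $[e,e'](p)=(u,z)$ is linear in $c'$ and independent of $x$. So $u\perp W$ for all $c'$ in a subspace of dimension at least $d-3m\geq4$. For such $c'$ the right side is linear in $\xi$, by \eqref{eq_theta}. We can therefore find $w_1,w_2$, independent modulo $\spn(v,w)$, and linear forms $l_1,l_2$, with $b\;\xi\cdot w_i=l_i(\xi)$. By homogeneity $l_1(\xi)\,(\xi\cdot w_2)=l_2(\xi)\,(\xi\cdot w_1)$ on the whole of $\{v,w\}^\perp$. It follows that $l_1(\xi)$ is a constant multiple of $\xi\cdot w_1$ there, which proves \eqref{eq_lie}. Evaluating at a smoothly varying $\xi$ shows that $b$ is smooth in $(p,c,\kappa)$.

\smallskip\noindent\textbf{4.} We now choose $S=\{x_1,\dotsc,x_s\}$. For $\xi\in\Pi(p_0)$ near $\mu^0$, let $\Theta(\xi)$ be the value of $\theta_{x(y_0,\xi),0}$ at $p_0$. These covectors annihilate all $e_{c,0}$, so they lie in a space $H$ of dimension at most $2s-d\leq s+20\rho$. Put $r=20\rho+3$, and note that $r\leq d-2$.

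The restrictions of the functionals $\xi$ to $L(p_0)$ span a space of dimension at least $d-1$. Choose $\xi_1,\dotsc,\xi_{r-1}$ with independent restrictions, and consider the non-empty open set of those $\xi$ whose restriction is independent of theirs. By \eqref{eq_vertical}, the map $\Theta$ sends this set smoothly to the projectivization of $H/\spn(\Theta(\xi_1),\dotsc,\Theta(\xi_{r-1}))$. The source has dimension $s-2$ and the target has dimension at most $s-3$. By the constant rank theorem some fiber is infinite. Take distinct $\xi_r,\dotsc,\xi_s$ in that fiber, and put $x_i=x(y_0,\xi_i)$. Then all the $\Theta(\xi_i)$ lie in the span $H_0$ of the first $r$ of them.

\smallskip\noindent\textbf{5.} Finally we construct $T$. Since $r\leq d-2$, there is a smooth function $c(p)$ near $p_0$ such that $w=w_{c(p)}(p)$ is not parallel to $v$, and is orthogonal to $\nabla_yf(x_i,y)$ for all $i\leq r$. Solve
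\[
\dot p=e_{c(p),\kappa}(p),\qquad\dot\kappa=b(p,c(p),\kappa)
\]
for a short time, starting at $(p_0,0)$. In local coordinates on $\cM$, regard $\theta$ as a row vector, and let $J$ be the Jacobian matrix of $e_{c,\kappa}$ with $c$ and $\kappa$ frozen. Then $\mathcal L_e\theta=e(\theta)+\theta J$. Let $R$ be the solution of $\dot R=JR$ that starts at the identity. For fixed $x$, the derivative of $\theta_{x,\kappa}R$ along the trajectory is $(\mathcal L_e\theta-b\,dF)R$. By step~3, wherever $F=G=\xi\cdot w=0$ we have
\begin{equation}\label{eq_ode}
\dot F=0,\qquad\dot G=0,\qquad(\theta R)^{\boldsymbol\cdot}=a\,\theta R.
\end{equation}
By \eqref{eq_jet}, the functions $F$, $G$ and $\xi\cdot w$ have independent differentials in $x$. So, after a smooth extension of $a$, the equations \eqref{eq_ode} hold nearby with errors $O(\abs{F}+\abs{G}+\abs{\xi\cdot w})$.

For $i\leq r$ our vector field is tangent to $\cM_{x_i}\times\R$. So the trajectory stays in this manifold, and \eqref{eq_ode} holds exactly for $x=x_i$. Hence the covectors $\theta_{x_i,\kappa}R$ with $i\leq r$ span $H_0$ at all times.

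Now let $x=x_i$ with $i>r$, and let $\vartheta$ be the class of $\theta_{x,\kappa}R$ modulo $H_0$. The forms $\theta_{x_1,\kappa},\dotsc,\theta_{x_r,\kappa}$ vanish on $(0,w)$, so \eqref{eq_vertical} gives $\xi\cdot w=O(\abs{\vartheta})$. Therefore the derivative of $(F,G,\vartheta)$ is $O(\abs{F}+\abs{G}+\abs{\vartheta})$. This vector is zero initially, and by Gronwall's inequality it stays zero. Thus $f(x_i,y)=0$ along the trajectory for every $i\leq s$. As $\dot y=w\neq0$, the set $T$ of values of $y$ is infinite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_real}]
By Proposition~\ref{prop_thin} we may assume that some configuration $(y_0,\xi_1,\eta_1,\dotsc,\xi_m,\eta_m)$ is not thin. Put $q_j=q_{\xi_j,\eta_j}$ and $\mu_j=(\xi_j+\eta_j)/2$. Since $\dim K=s-2m\geq m$, Lemma~\ref{lem_zeros} gives an $m$-dimensional subspace $E\subset K$ on which a system
\begin{equation}\label{eq_model}
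q_j(u)+a_j\cdot u+b_j=0,\qquad j=1,\dotsc,m,
\end{equation}
has $t\geq\frac16(1.09)^{\lfloor\rho/40000\rfloor}$ simple solutions. Subtracting a multiple of $\mu_j\in E^\perp$, we may assume that the last coordinate of $a_j$ is zero.

Extend $\xi_1,\eta_1,\dotsc,\xi_m,\eta_m$ to a basis $\zeta_1,\dotsc,\zeta_{s-m}$ of $E^\perp$ consisting of points of $\Omega$. Write $f_\zeta=f(x(y_0,\zeta),\cdot)$. Near $y_0$ the functions $f_{\zeta_i}$ cut out a manifold with a parametrization $\sigma(u)=y_0+u+O(\abs{u}^2)$, where $u\in E$. On this manifold $f_{\mu_j}$ equals $f_{\mu_j}-\frac12f_{\xi_j}-\frac12f_{\eta_j}$, whose gradient at $y_0$ is zero. Hence $f_{\mu_j}(\sigma(u))=\frac12q_j(u)+O(\abs{u}^3)$.

By \eqref{eq_jet}, there are smooth curves $x_j(\delta)$ with $x_j(0)=x(y_0,\mu_j)$ such that
\[
f(x_j(\delta),y_0)=\tfrac12\delta^2b_j,\qquad\nabla_yf(x_j(\delta),y_0)=\mu_j+\tfrac12\delta a_j.
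\]
As $\delta\to0$, the functions $2\delta^{-2}f(x_j(\delta),\sigma(\delta u))$ converge to the left sides of \eqref{eq_model}, in $C^1$ on compact sets. For small $\delta>0$ they therefore have at least $t$ common zeros. The corresponding points $\sigma(\delta u)$ form a grid with the $s$ distinct points $x(y_0,\zeta_i)$ and $x_j(\delta)$. Since $\rho=\lfloor s/50\rfloor$, the number $t$ is exponential in $s$.
\end{proof}

\section{Nondegenerate systems of quadrics}

In this section we prove Proposition~\ref{prop_nondeg}. As in \cite{BBK,Bukh}, we add equations one at a time and use Hilbert functions to measure how exceptional it is for an equation not to lower the dimension. For quadrics a single such failure is not exceptional enough, so we arrange that a curve of solutions forces many failures.

For a tuple $a$ of $N$ complex numbers, define its \emph{defect} over a field $K$ as $\df(a/K)=N-\operatorname{trdeg}_KK(a)$. A polynomial stands here for its tuple of coefficients. We have $\df(a,a'/K)=\df(a/K)+\df(a'/K(a))$. Replacing $K$ by an extension of transcendence degree $k$ raises the defect by at most $k$.

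Suppose that $Y$ is defined over $K$, and that each of $g_1,\dotsc,g_n$ is written as a linear combination of a fixed list of polynomials over $K$. Let $\Gamma\subset Y$ be an irreducible curve on which all the $g_i$ vanish. Choose irreducible varieties $Y_0\supset Y_1\supset\dotsb\supset Y_n\supset\Gamma$, where $Y_0$ is a component of $Y$, and $Y_i$ is a component of $Y_{i-1}\cap\{g_i=0\}$. Call step $i$ \emph{idle} if $g_i$ vanishes on $Y_{i-1}$. Every other step lowers the dimension by one. The variety $Y_{i-1}$ is defined over the algebraic closure of $K(g_1,\dotsc,g_{i-1})$, so an idle step confines $g_i$ to a linear subspace defined over that field. Hence
\begin{equation}\label{eq_idle}
\df(g_1,\dotsc,g_n/K)\geq\sum_{i\text{ idle}}H_i,
\end{equation}
where $H_i$ is the dimension of the space of functions on $Y_{i-1}$ spanned by the $i$th list.

\begin{proof}[Proof of Proposition~\ref{prop_nondeg}]
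Let $x_1,\dotsc,x_s\in X$ be distinct, and let $K'=K(x_1,\dotsc,x_s)$. This field has transcendence degree at most $s^2$ over $K$, so $\df(h,C/K')\leq s^2$. Write
\[
g_i(y)=f(x_i,y)=Q_i(y)+P_i(h_1(y),\dotsc,h_\ell(y)),
\]
where $\deg Q_i\leq2$ and $\deg P_i\leq D$. The coefficient vector of $g_i$ with respect to the list $\psi_h$ is $\varphi(x_i)^TC$. The rows $\varphi(x_i)^T$ are independent, so they can be completed to an invertible matrix over $K'(h)$. Multiplying $C$ by this matrix does not change the field $K'(h,C)$. Therefore
\begin{equation}\label{eq_defect}
\df(h,g_1,\dotsc,g_s/K')\leq s^2.
\end{equation}

We first show that the $g_i$ have finitely many common zeros in $Y$. Suppose that they vanish on an irreducible curve $\Gamma$. Then one of the $s$ steps is idle. If some $h_j$ is non-constant on $\Gamma$, then $1,h_j,\dotsc,h_j^D$ are independent on every variety containing $\Gamma$. In that case \eqref{eq_idle} gives $\df(g_1,\dotsc,g_s/K'(h))>D$, contrary to \eqref{eq_defect}.

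So $h$ takes a constant value $z\in\C^\ell$ on $\Gamma$. Consider the sequence
\[
Q_1+P_1(z),\ \dotsc,\ Q_s+P_s(z),\quad h_1-z_1,\ \dotsc,\ h_\ell-z_\ell,
\]
written in the monomials of degree at most $2$ and at most $D$ respectively. These polynomials vanish on $\Gamma$. By \eqref{eq_defect}, their defect over $K'(z)$ is at most $s^2+\ell=D$. None of the last $\ell$ steps is idle, as it would contribute at least $D+1$ to \eqref{eq_idle}. Hence $\dim Y_s\geq\ell+1$, and at least $\ell+1$ of the first $s$ steps are idle. At each of them some $\ell+1$ coordinates are algebraically independent on $Y_{i-1}$. So \eqref{eq_idle} gives
\[
D\geq(\ell+1)\binom{\ell+3}{2}>\frac{\ell^3}2+\ell\geq D,
\]
a contradiction.

It remains to count the zeros. They give isolated solutions $(y,z)\in\C^{b+\ell}$ of the system formed by the $b-s$ equations of $Y$, the $s$ equations $Q_i(y)+P_i(z)=0$, and the $\ell$ equations $h_j(y)=z_j$. Substitute $y_k=u_k^D+a_k$, where $a_k$ differs from the $k$th coordinate of every zero. Each zero gives $D^b$ isolated solutions $(u,z)$. The new system has $b$ equations of degree at most $2D$, and $\ell$ equations of degree at most $D^2$. By B\'ezout's inequality \cite[Example~12.3.1]{Fulton}, the number of zeros is at most $(2D)^bD^{2\ell}/D^b=2^b\tau_s$.
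\end{proof}

\section{Quadratic regular embeddings}

In this section we prove Lemma~\ref{lem_reg}. If a subset of $\C^b$ is not $s$-regular, it contains a \emph{circuit}: a minimal set of $t\leq s$ points $p_1,\dotsc,p_t$ such that
\begin{equation}\label{eq_circuit}
\sum_ic_iQ(p_i)=0\qquad\text{whenever }\deg Q\leq2,
\end{equation}
for some non-zero $c_1,\dotsc,c_t$. A circuit imposes exactly $t-1$ conditions on polynomials of degree at most $2$. Any three distinct points impose independent conditions, so $t\geq4$.

\begin{proof}[Proof of Lemma~\ref{lem_reg}(a)]
Put $k=b-s=\lceil5s/4\rceil+3$. Take $k$ polynomials of degree $2$ on $\C^b$ with algebraically independent coefficients, and let $K$ be the field that these coefficients generate. Their zero set $Y'$ is non-empty and has pure dimension $s$.

Let $p=(p_1,\dotsc,p_t)$ be a circuit in $Y'$, and let $d=\lfloor t/2\rfloor$, so that $2\leq d\leq s/2$. Let $P$ be the $t$-by-$(b+1)$ matrix with rows $\sqrt{c_i}\,(1,p_i)$. Then \eqref{eq_circuit} says that $P^TP=0$. So the columns of $P$ lie in a maximal isotropic subspace of $\C^t$, which has dimension $d$. The variety of such subspaces has dimension $\binom d2$ if $t=2d$, and $\binom d2+d$ if $t=2d+1$.

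Suppose that $t=2d$. Then $p$ has transcendence degree at most $d(b+1)+\binom d2$ over $\Q$. Each of our $k$ polynomials satisfies $t-1$ independent linear conditions over $\Q(p)$. Consequently
\begin{align*}
\operatorname{trdeg}_KK(p)&\leq d(s+k+1)+\binom d2-k(2d-1)\\
&=s+d-(d-1)\Bigl(k-s-\frac d2\Bigr)\leq s+d-3(d-1)<s.
\end{align*}
If $t=2d+1$, the bound changes by $d-k<0$.

The union of all circuits in $Y'$ is a constructible set defined over $K$. We have shown that each of its points has transcendence degree less than $s$ over $K$, so its closure has dimension less than $s$. The complement of this closure in $Y'$ is the required variety.
\end{proof}

For part (b) we use a linear version of Kneser's theorem. For a subspace $A\subset\C^t$, let $A^2$ be the span of the coordinatewise products of pairs of its elements.

\begin{lemma}[Mirandola--Z\'emor {\cite[Lemma~2.7 and Theorem~3.3]{MZ}}]\label{lem_kneser}
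Let $A\subset\C^t$ be a non-zero subspace. The algebra $\{u\in\C^t:uA^2\subset A^2\}$ is spanned by the indicator vectors of the parts of a partition of $\{1,\dotsc,t\}$. If there are $k$ parts, then $\dim A^2\geq2\dim A-k$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem_reg}(b)]
Define $Y\subset\C^{6s}$ by the equations
\[
y_{s+j}=Q_j(y_1,\dotsc,y_{s+j-1}),\qquad j=1,\dotsc,5s,
\]
where $\deg Q_j\leq2$. It is a quadratic variety, and a graph over $\C^s$. The choices of the $Q_j$ for which $Y$ is $s$-regular form a constructible set defined over $\Q$. To find a rational point in this set, it suffices to show that it contains a point with algebraically independent coordinates.

Take such $Q_j$, and suppose that $p_1,\dotsc,p_t\in Y$ is a circuit. Regard functions on the circuit as vectors in $\C^t$. Let $A_j$ be the span of $1,y_1,\dotsc,y_{s+j}$, and put $\alpha=\dim A_0$. Each $A_j$ separates the points of the circuit.

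Apply Lemma~\ref{lem_kneser} to $A=A_j$. The space $A^2$ is the direct sum of its restrictions to the parts. By \eqref{eq_circuit}, on each part $I$ we have $\sum_{i\in I}c_iu_i=0$ for all $u\in A^2$. Since three points impose independent conditions, $\abs{I}\geq4$, and the restriction of $A^2$ to $I$ has dimension at least $3$. So $k\leq\frac13\dim A^2$, and the lemma gives
\begin{equation}\label{eq_growth}
\dim A_j^2-\dim A_j\geq\tfrac12\dim A_j\geq\alpha/2.
\end{equation}

Let $K_0$ be the field generated by the first $s$ coordinates of the $p_i$. These coordinates amount to $s$ vectors in an $\alpha$-dimensional subspace of $\C^t$. So $K_0$ has transcendence degree at most $\alpha(t-\alpha)+\alpha s\leq2\alpha s$, and $\df(Q_1,\dotsc,Q_{5s}/K_0)\leq2\alpha s$.

On the other hand, every $A_j$ is isotropic for the non-degenerate form $\sum c_iu_i^2$, and so has dimension at most $s/2$. Hence $A_j=A_{j-1}$ for at least $9s/2$ indices $j$. For each of them, $Q_j$ lies in a subspace of codimension $\dim A_{j-1}^2-\dim A_{j-1}$ defined over $K_0(Q_1,\dotsc,Q_{j-1})$. By \eqref{eq_growth} the defect is at least $9\alpha s/4$, a contradiction.
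\end{proof}

\begin{thebibliography}{BCR98}

\bibitem[ARS99]{ARS} N.~Alon, L.~R\'onyai, T.~Szab\'o. Norm-graphs: variations and applications. \emph{J. Combin. Theory Ser. B} 76 (1999), 280--290.

\bibitem[BBK13]{BBK} P.~V.~M.~Blagojevi\'c, B.~Bukh, R.~Karasev. Tur\'an numbers for $K_{s,t}$-free graphs: topological obstructions and algebraic constructions. \emph{Israel J. Math.} 197 (2013), 199--214. arXiv:1108.5254.

\bibitem[BCR98]{BCR} J.~Bochnak, M.~Coste, M.-F.~Roy. \emph{Real Algebraic Geometry}. Springer, 1998.

\bibitem[Bro66]{Brown} W.~G.~Brown. On graphs that do not contain a Thomsen graph. \emph{Canad. Math. Bull.} 9 (1966), 281--285.

\bibitem[Buk24]{Bukh} B.~Bukh. Extremal graphs without exponentially small bicliques. \emph{Duke Math. J.} 173 (2024), 2039--2062. arXiv:2107.04167.

\bibitem[Chi89]{Chirka} E.~M.~Chirka. \emph{Complex Analytic Sets}. Kluwer, 1989.

\bibitem[Der22]{Derksen} H.~Derksen. The $G$-stable rank for tensors and the cap set problem. \emph{Algebra Number Theory} 16 (2022), 1071--1097.

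\bibitem[EK95]{EK} A.~Edelman, E.~Kostlan. How many zeros of a random polynomial are real? \emph{Bull. Amer. Math. Soc.} 32 (1995), 1--37.

\bibitem[ERS66]{ERS} P.~Erd\H{o}s, A.~R\'enyi, V.~T.~S\'os. On a problem of graph theory. \emph{Studia Sci. Math. Hungar.} 1 (1966), 215--235.

\bibitem[Ful98]{Fulton} W.~Fulton. \emph{Intersection Theory}, second edition. Springer, 1998.

\bibitem[GH79]{GH} P.~Griffiths, J.~Harris. Algebraic geometry and local differential geometry. \emph{Ann. Sci. \'Ecole Norm. Sup.} 12 (1979), 355--452.

\bibitem[How93]{Howard} R.~Howard. The kinematic formula in Riemannian homogeneous spaces. \emph{Mem. Amer. Math. Soc.} 106 (1993), no.~509.

\bibitem[KN79]{KN} G.~Kempf, L.~Ness. The length of vectors in representation spaces. In \emph{Algebraic Geometry}, Lecture Notes in Math. 732, Springer, 1979, 233--243.

\bibitem[KRS96]{KRS} J.~Koll\'ar, L.~R\'onyai, T.~Szab\'o. Norm-graphs and bipartite Tur\'an numbers. \emph{Combinatorica} 16 (1996), 399--406.

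\bibitem[KST54]{KST} T.~K\H{o}v\'ari, V.~T.~S\'os, P.~Tur\'an. On a problem of K.~Zarankiewicz. \emph{Colloq. Math.} 3 (1954), 50--57.

\bibitem[LW54]{LW} S.~Lang, A.~Weil. Number of points of varieties in finite fields. \emph{Amer. J. Math.} 76 (1954), 819--827.

\bibitem[Mar02]{Marker} D.~Marker. \emph{Model Theory: An Introduction}. Springer, 2002.

\bibitem[MZ15]{MZ} D.~Mirandola, G.~Z\'emor. Critical pairs for the product Singleton bound. \emph{IEEE Trans. Inform. Theory} 61 (2015), 4928--4937. arXiv:1501.06419.

\end{thebibliography}

\end{document}
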